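\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\PC}{\mathcal{PC}}
\newcommand{\one}{\mathbf 1}
\newcommand{\en}{\epsilon_n}

\title{\bf Densest Subgraphs of a Dense Random Graph.\\ The Correction Term, Limit Laws and the Overlap Gap Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest number of edges spanned by $K=n^\alpha$ nodes of $\G(n,1/2)$, for every $\alpha\in(0,1)$. We show that the first moment prediction is exact on the scale of the fluctuations if and only if $\alpha\le 1/9$. For $\alpha>1/9$ the optimum falls short of it by
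\[
\Big(\frac{2e^{-3/8}}{3\sqrt{2\pi}}+o(1)\Big)\frac{K^{13/8}}{n^{1/8}\log(n/K)} .
\]
This sharpens the asymptotics of El Cheairi and Gamarnik, corrects their refined estimates, and disproves their conjectured lower bound. We also find the limit law in the whole range. It is Gumbel for $\alpha<2/3$ and Gaussian for $\alpha\ge 2/3$. These results hold for all i.i.d.\ edge weights with an exponential moment.

Finally, we prove unconditionally that the Planted Clique model has the Overlap Gap Property for every $\alpha<2/3$, and that its overlap profile is increasing for $\alpha>2/3$.
\end{abstract}

\tableofcontents

\section{Introduction.}

How many edges can $K$ nodes of $\G(n,1/2)$ span? For $K=\Theta(\log n)$ the answer is in \cite{BBSV}, and for $K=\Theta(n)$ it is governed by a Parisi formula \cite{GJS}. Here we take $K=n^\alpha$ with $\alpha\in(0,1)$. If the $\binom nK$ edge counts were independent, their maximum would be close to
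\begin{equation}\label{eq:guess}
\frac12\binom K2+\frac12V(n,K),\qquad V(n,K)\triangleq\sqrt{2\binom K2\log\binom nK}.
\end{equation}
Gamarnik and Zadik \cite{GZ} proved that for $\alpha<1/2$ the error in \eqref{eq:guess} is smaller than $K^{3/2}$ by a power of $n$. A Gaussian model with a planted signal was analyzed in \cite{BWZ}. El Cheairi and Gamarnik \cite{EG} considered all $\alpha$. They stated the error bounds $O(\sqrt{K\log^3n})$, $O(K\log n)$ and $O(K^{5/2}n^{-1}\sqrt{\log n})$ in the ranges $(0,1/2)$, $[1/2,2/3)$ and $[2/3,1)$, and conjectured that the second can be lowered to $o(K\log n)$. A limit law is known for the closely related problem of the largest $K\times K$ submatrix of a Gaussian matrix, where Bhamidi, Dey and Nobel \cite{BDN} obtained Gumbel fluctuations for $K=O(\log n/\log\log n)$. We know of no limit law for polynomial $K$.

Our first result determines the error in \eqref{eq:guess}. For $\alpha>1/9$ it is negative and of order $K^{3/2}(K/n)^{1/8}/\log n$, and we compute the constant. For $\alpha\le1/9$ we obtain a Gumbel law with explicit centering. Our second result gives the limit law for every $\alpha$. The fluctuations are Gumbel of order $\sqrt{K/\log n}$ when $\alpha<2/3$, and Gaussian of order $K^2/n$ when $\alpha\ge2/3$. For $\alpha>1/9$ we determine the centering only up to a factor $1+o(1)$ in the correction term, and not on the scale of the fluctuations.

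The first result confirms the leading asymptotics of \cite{EG}. It contradicts the refined lower bounds stated there for every $\alpha>1/9$, and the conjecture as well. For $\alpha>1/5$ it also rules out the Gaussian error bound which \cite{EG} reads informally from \cite{BWZ}. The difficulty lies in the proposition of \cite{EG} that bounds the second moment sum over overlaps $l=xK$. The exponent $g_n(x)$ used there tends to $-\infty$ for each fixed $x\in(0,1)$, but it is positive near $x=1$, so the sum does not tend to zero.

There is a simple reason for the correction. The optimal set cannot be improved by exchanging one node. When $\alpha>1/9$, a typical set of density \eqref{eq:guess} has roughly $K(K/n)^{1/8}$ nodes that can be exchanged with profit, and having none is a large deviation. The same comparison of inside and outside degrees produces the exponent $1/9$ in the work of Hajek, Wu and Xu \cite{HWX} on exact recovery of a planted community.

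Our last result concerns the Planted Clique model. Gamarnik and Zadik \cite{GZ} conjectured that its dense $K$-node subgraphs have the Overlap Gap Property (OGP) up to $\alpha=2/3$, and proved this for $\alpha<0.0917$. In \cite{EG} the OGP is deduced for $\alpha<1/2$, and conditionally for $\alpha<2/3$, from an error bound $o(K\log n)$ in \eqref{eq:guess}. By our first result such a bound holds only for $\alpha\le1/5$. We prove the OGP for all $\alpha<2/3$ by a comparison which does not use the value of the optimum.

We now describe the proofs. We count \emph{peaks}, that is, sets which are denser than every set they overlap substantially. We then introduce a random level $\tau$ above which there are about $n^{10}$ peaks. It is much better concentrated than the optimum, and this turns the expected number of peaks into a lower bound without a second moment computation. The use of concentration to boost a weak estimate goes back to Frieze \cite{Fr}, and the gain from many nearly orthogonal solutions is an idea of Subag \cite{Su}. An approximate integration by parts shows that the optimum lies at a Gumbel distance above $\tau$. A cavity argument shows that $\tau$ is essentially a linear function of the total edge weight. The resulting picture of small, nearly independent clusters agrees with the replica predictions of \cite{EKPZ}, and with the results of \cite{SZ} for spherical spin glasses.

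Some notation is used throughout. The letters $c,C$ denote positive constants, which may depend on $\alpha$ and on the weight distribution and may change between lines. We write $\en$ for any quantity that is $O(n^{-c})$, and call a quantity \emph{negligible} if it is $O(\exp(-n^c))$. The standard normal tail is $\bar\Phi$ and its density is $\phi$. The Gumbel law has distribution function $\exp(-e^{-x})$, and $\Rightarrow$ is convergence in distribution. We always assume that $n$ is large.

\section{Problem Formulation and the Main Results.}

Fix $\alpha\in(0,1)$ and put
\[
K=\lfloor n^\alpha\rfloor,\qquad N=\binom K2,\qquad p=K/n,\qquad L=\log(n/K).
\]
Let $\mathcal D$ be a distribution with mean $0$ and variance $1$, whose log-moment generating function $\Lambda$ is finite near $0$. The disorder consists of i.i.d.\ weights $Z_e\sim\mathcal D$ indexed by the pairs $e\subset[n]$. The letters $S,T,A$ denote $K$-subsets of $[n]$, and
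\[
Z_S\triangleq\sum_{e\subset S}Z_e,\qquad Z_{v,S}\triangleq\sum_{u\in S\setminus\{v\}}Z_{uv},\qquad \Psi=\Psi_K^{\mathcal D}\triangleq\max_SZ_S .
\]
Define $\beta>0$ and the first moment value $V$ by
\begin{equation}\label{eq:beta}
V=N\Lambda'(\beta),\qquad \beta V-N\Lambda(\beta)=\log\binom nK .
\end{equation}
Since $\log\binom nK=K(L+1+\en)$, we have $\beta^2K=4(L+1)+\en$. For Gaussian weights $V=V(n,K)$. For the Rademacher distribution $\mathcal R$, a Taylor expansion gives $V=V(n,K)-(\frac13+o(1))\sqrt{KL^3}$.

\subsection{The Optimal Value and Its Fluctuations}

\begin{theorem}\label{thm:value}
\textup{(a)} If $\alpha\le1/9$, then $\beta(\Psi-V)+\frac12\log(4\pi KL)\Rightarrow\mathrm{Gumbel}$.

\textup{(b)} If $\alpha>1/9$, then with high probability (w.h.p.)
\[
\Psi=V-(c_*+o(1))\frac{K^{13/8}}{n^{1/8}L},\qquad c_*\triangleq\frac{4e^{-3/8}}{3\sqrt{2\pi}} .
\]
\end{theorem}

\begin{theorem}\label{thm:law}
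There is a deterministic sequence $m_n$ such that
\[
2\sqrt{L/K}\,(\Psi-m_n)\Rightarrow\mathrm{Gumbel}\quad\text{if }\alpha<\tfrac23,\qquad\qquad
\frac{\sqrt2\,n}{K^2}(\Psi-m_n)\Rightarrow\mathcal N(0,1)\quad\text{if }\alpha\ge\tfrac23 .
\]
\end{theorem}

The densest $K$-node subgraph of $\G(n,1/2)$ has $\frac12N+\frac12\Psi_K^{\mathcal R}$ edges, so both theorems apply to it. In particular we obtain the following.

\begin{corollary}
If $\alpha\in(1/9,1)$, then w.h.p.\ the largest number of edges spanned by $K$ nodes of $\G(n,1/2)$ is
\[
\frac12\binom K2+\frac12V(n,K)-\Big(\frac{c_*}2+o(1)\Big)\frac{K^{13/8}}{n^{1/8}\log(n/K)} .
\]
\end{corollary}

\subsection{The Planted Clique Problem and the Overlap Gap Property}

Add to $\G(n,1/2)$ all edges inside $\PC=[K]$. Let $\Psi_K(z)$ be the largest number of edges spanned by a $K$-set with exactly $z$ nodes in $\PC$. The OGP is the statement that this profile has a dip between the typical overlap $K^2/n$ and the full overlap $K$; see \cite{GZ,EG}.

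\begin{theorem}\label{thm:ogp}
\textup{(a)} Let $\alpha<2/3$. There is $c_0>0$ such that, for $\lambda=\lfloor c_0\sqrt{K\log n}\rfloor$ and any integers $0\le z_0=O(K^2/n)$, w.h.p.
\[
\max_{\lambda/2\le z\le\lambda}\Psi_K(z)\le\min\big\{\Psi_K(z_0),\Psi_K(\lfloor K/2\rfloor)\big\}-\lambda^2/3 .
\]
\textup{(b)} Let $\alpha>2/3$. Then w.h.p.\ $\Psi_K(z)$ is strictly increasing on $\lfloor K^2/n\rfloor\le z\le K$.
\end{theorem}

Part (a) is the conclusion stated conditionally in \cite{EG}. Part (b) is elementary, and shows that the exponent $2/3$ is sharp. We do not treat the profile at $\alpha=2/3$.

\section{Preliminary Results.}

\subsection{Tail Bounds and Parameters.}

Condition $\mathcal D$ on $|Z|\le\log^2n$, add an independent uniform variable on $[-n^{-6},n^{-6}]$, and standardize. Under the natural coupling $\Psi$ changes by $o(1)$ w.h.p. The functions $\Lambda,\Lambda'$ change by $O(n^{-6})$ on $[0,3\beta]$, so $\beta$ changes by $O(n^{-5})$ and $V$ by $o(1)$. Until Section \ref{sec:ogp} we may therefore assume that $\mathcal D$, which now depends on $n$, has no atoms and that
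\[
|Z_e|\le B\triangleq2\log^2n .
\]
Then the $Z_S$ are almost surely distinct, and $\Lambda''=1+O(B\beta)$ on $[0,3\beta]$.

Besides the inequalities of Hoeffding, Harris, Efron--Stein (see \cite{BLM}) and Berry--Esseen, we use two classical results.
\begin{itemize}
\item[(T1)] (Talagrand \cite{Ta}.) If $F$ is a convex $\sigma$-Lipschitz function of independent variables in $[-B,B]$, then $\p(|F-\E F|\ge x)\le C\exp(-cx^2/(B\sigma)^2)$. The same holds around a median.
\item[(T2)] (Feller \cite{Fe}.) Let $X$ be a sum of independent variables in $[-B,B]$, with $\operatorname{Var}X=\sigma^2$. If $x\ge0$ and $B(1+x^3)=o(\sigma)$, then $\p(\pm(X-\E X)\ge x\sigma)=(1+O(B(1+x^3)/\sigma))\bar\Phi(x)$.
\end{itemize}
Set $\delta=\alpha(1-\alpha)/1000$ and
\[
M=\frac{2c_*Kp^{1/8}}{\sqrt L},\qquad D=n^\delta(M+1),\qquad d=\lfloor Kn^{-\delta}\rfloor,\qquad \eta=\sqrt K\,n^{-\delta/3}.
\]
The correction term in Theorem \ref{thm:value}(b) is $(1+o(1))M/\beta$. We have $M\to0$ if $\alpha\le1/9$, and $M\ge n^c$ otherwise. Also
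\[
Kp\le M,\qquad D\le Kn^{-100\delta},\qquad \beta\eta=\en,\qquad \eta^2\ge dn^{\delta/3}.
\]

\subsection{The Tilted Measure.}

Let $\Q_S^\lambda$ be the measure with $d\Q_S^\lambda/d\p=e^{\lambda Z_S-N\Lambda(\lambda)}$, and let $\Q_S=\Q_S^\beta$. The weights remain independent under it. By \eqref{eq:beta},
\begin{equation}\label{eq:tilt}
\frac{d\p}{d\Q_S}=\binom nK^{-1}e^{-\beta(Z_S-V)} .
\end{equation}
Define
\[
a(\theta)=K\bar\Phi\Big(\frac{\beta K-\theta}{\sqrt K}\Big),\qquad b(\theta)=n\bar\Phi\Big(\frac{\theta}{\sqrt K}\Big).
\]
By (T2), uniformly for $\theta\in[0,\beta K]$, $\theta'=\theta+O(\eta)$ and $|\lambda-\beta|\le\eta/K$,
\begin{equation}\label{eq:deg}
\Q_S^\lambda(Z_{v,S}<\theta')=(1+\en)\frac{a(\theta)}K\quad(v\in S),\qquad
\Q_S^\lambda(Z_{v,S}>\theta')=(1+\en)\frac{b(\theta)}n\quad(v\notin S).
\end{equation}
We write $\cI(\theta)=\{\min_{v\in S}Z_{v,S}\ge\theta\}$ and $\cO(\theta)=\{\max_{v\notin S}Z_{v,S}\le\theta\}$. The second event is independent of the weights inside $S$.

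\begin{lemma}\label{lem:M}
The function $a+b$ has minimum $(1+o(1))M$, attained at a point $\theta_*\sim\frac34\beta K$.
\end{lemma}
\begin{proof}
Put $s=\beta\sqrt K$ and $x=\theta/\sqrt K$. The derivative changes sign once, where $K\phi(s-x)=n\phi(x)$, that is at $x=s/2+L/s$. Since $s^2=4(L+1)+o(1)$, at this point $s-x=s/4+(1+o(1))/s$ and $(s-x)^2/2=L/8+3/8+o(1)$. Hence
\[
a+b\sim K\phi(s-x)\Big(\frac4s+\frac4{3s}\Big)\sim\frac{Kp^{1/8}e^{-3/8}}{\sqrt{2\pi}}\cdot\frac8{3\sqrt L}=M .\qedhere
\]
\end{proof}

Define $\theta_1\in(0,\beta K)$ by $b(\theta_1)=10d$. Call $S$ \emph{high} if $Z_S\ge V-D/\beta$, and \emph{very high} if $Z_S\ge V-D/(2\beta)$. Call $S$ \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] No high $T$ satisfies both $Z_T\ge Z_S$ and $D<|S\cap T|<K-d$.
\item[(R2)] If $j=|S\setminus T|\le d$, then $\big|Z_T-Z_S-\sum_{v\in T\setminus S}Z_{v,S}+\sum_{v\in S\setminus T}Z_{v,S}\big|\le j\eta$.
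\item[(R3)] $|Z_{v,S}|\le B^2\sqrt{KD}$ for all $v\in[n]$.
\item[(R4)] At least $3d$ nodes $v\notin S$ have $Z_{v,S}\ge\theta_1$.
\end{itemize}

\begin{lemma}\label{lem:reg}
The expected number of high sets which are not regular is at most $e^{-D}$.
\end{lemma}
\begin{proof}
By \eqref{eq:tilt} it suffices to show that $\Q_S(S\text{ is not regular})\le e^{-cD\log n}$.

For (R1), write $l=qK=|S\cap T|$, and first let $D<l\le K/3$. Markov's inequality for $e^{\beta Z_T}$ gives
\[
\Q_S(T\text{ is high})\le e^D\binom nK^{-1}\exp\Big(\binom l2\big(\Lambda(2\beta)-2\Lambda(\beta)\big)\Big)\le e^D\binom nK^{-1}e^{2.1qlL}.
\]
The fraction of sets $T$ with overlap $l$ is at most $\binom Klp^l\le(ep/q)^l$. So this overlap contributes at most $\exp(D+l[\log(ep/q)+2.1qL])$. The bracket is convex in $q$, and is at most $-c\log n$ at both $q=D/K$ and $q=1/3$. This gives the required bound.

Next let $l>K/3$ and $j=K-l>d$. Each of $X=Z_S-Z_{S\cap T}$ and $X'=Z_T-Z_{S\cap T}$ is a sum of $m=j(K+l-1)/2$ weights, and $\beta^2m\ge(8/3-o(1))jL$. The weights in $X$ are tilted and those in $X'$ are not. If $Z_T\ge Z_S$, then $X\le0.9\beta m$ or $X'\ge0.9\beta m$. By Chernoff's bound these events have probabilities at most
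\[
e^{-(0.005-o(1))\beta^2m}\le e^{-0.013jL}\qquad\text{and}\qquad e^{-(0.405-o(1))\beta^2m}\le e^{-1.07jL}.
\]
There are $\binom Kj\le(en^\delta)^j\le e^{0.002jL}$ variables $X$, and at most $\binom Kj\binom nj\le e^{1.004jL}$ variables $X'$. The total over $j>d$ is at most $e^{-d}$.

In (R2), the expression to be bounded equals $\sum_{u<v}x_ux_vZ_{uv}$ with $x=\one_T-\one_S$. It has at most $2j^2$ terms, and its mean lies in $[0,\beta j^2]\subset[0,j\eta/2]$. Hoeffding's inequality bounds the failure probability by $2e^{-c\eta^2/B^2}$, which survives a union bound over at most $n^{3d}$ sets $T$. Hoeffding's inequality also gives (R3). In (R4) the count is binomial with mean $(10+o(1))d$, so it is below $3d$ with probability at most $e^{-d}$.
\end{proof}

\section{The Upper Bound.}

\begin{proposition}\label{prop:upper}
If $\alpha>1/9$, then w.h.p.\ $\Psi\le V-(1-o(1))M/\beta$.
\end{proposition}
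\begin{proof}
Define $\theta_2\in(\theta_*,\beta K)$ by $a(\theta_2)=2M$. We claim that, uniformly for $\theta\in[0,\theta_2]$,
\begin{equation}\label{eq:mindeg}
\Q_S(\cI(\theta))\le e^{-(1-o(1))a(\theta)} .
\end{equation}
We may assume that the left side is at least $e^{-2M}$. Take $S=[K]$, work under $\Q_S$, fix $i\le K-d$, and let $\cE_i=\{Z_{u,S}\ge\theta\text{ for all }u<i\}$. Let $X$ be the total weight between $\{1,\dots,i-1\}$ and $\{i,\dots,K\}$. Since $\Q_S(\cE_i)\ge e^{-2M}$, Hoeffding's inequality gives
\[
\E[X\mid\cE_i]-\E X\le CB\sqrt{MK(K-i+1)} .
\]
Given $\cE_i$, the nodes $i,\dots,K$ are exchangeable, and the weights among them are unaffected. Therefore
\[
\E[Z_{i,S}\mid\cE_i]-\E Z_{i,S}\le CB\sqrt{MK/d}=o(\eta).
\]
Now condition further on all weights not incident to $i$. The weights $Z_{iu}$ are then independent, and each is conditioned at most to exceed a threshold. Each is thus stochastically larger than before. By Markov's inequality, with probability $1-o(1)$ their means have increased by at most $\eta$ in total. In that case a monotone coupling shows that their variances have changed by at most $4B\eta$ in total. So (T2) gives $\Q_S(Z_{i,S}<\theta\mid\cE_i)\ge(1-o(1))a(\theta)/K$. Multiplying the complementary probabilities over $i\le K-d$ proves \eqref{eq:mindeg}.

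By \eqref{eq:deg}, $\Q_S(\cO(\theta+2B))\le e^{-(1-o(1))b(\theta)}$ in the same range. Lemma \ref{lem:M} now gives
\[
\Q_S\big(\cI(\theta)\cap\cO(\theta+2B)\big)\le e^{-(1-o(1))M}.
\]
By monotonicity of the two events this extends to all real $\theta$.

If $S$ is optimal, then $Z_{v,S}-Z_{uv}\le Z_{u,S}$ for all $u\in S$ and $v\notin S$. Hence $\cI(\theta)\cap\cO(\theta+2B)$ holds for some integer $|\theta|\le BK$. By \eqref{eq:tilt},
\[
\p(\Psi\ge V-u/\beta)\le3BK\,e^{u-(1-o(1))M},
\]
and $M\ge n^c$ completes the proof.
\end{proof}

\section{The Lower Bound. Preliminary Estimates.}

\subsection{Counting Peaks.}

Call $S$ a \emph{peak} if $Z_S>Z_T$ for all $T\ne S$ with $|S\cap T|>D$. Let $\cP$ be the family of peaks, and let $Y(t)$ be the number of peaks with $Z_S\ge t$. Call a family of sets \emph{separated} if any two members share at most $D$ nodes. The family $\cP$ is always separated.

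\begin{proposition}\label{prop:count}
\textup{(a)} If $\alpha\le1/9$, then $\E Y(V-u/\beta)\sim e^u/\sqrt{4\pi KL}$, uniformly for $|u|\le\log^2n$.

\textup{(b)} If $\alpha>1/9$, then $\E Y(V-u/\beta)\ge e^{u-(1+o(1))M}$, uniformly for $M\le u\le2M$.
\end{proposition}
\begin{proof}
Put $t=V-u/\beta$, $\cI=\cI(\theta_*+\eta)$ and $\cO=\cO(\theta_*-\eta)$. By (R1) and (R2), a regular high set satisfying $\cI\cap\cO$ is a peak. By Lemma \ref{lem:reg},
\[
\binom nK\p(Z_S\ge t,\cI,\cO)-e^{-D}\le\E Y(t)\le\binom nK\p(Z_S\ge t).
\]

(a) Under $\Q_S$, the distribution function of $Z_S-V$ is within $O(B/K)$ of that of $\mathcal N(0,N\Lambda''(\beta))$. The function $x\mapsto e^{-\beta x}\one\{\beta x\ge-u\}$ has integral $e^u/\beta$ and total variation $2e^u$. As $B\beta\to0$, \eqref{eq:tilt} gives
\[
\binom nK\p(Z_S\ge t)\sim\frac{e^u}{\beta\sqrt{2\pi N}}\sim\frac{e^u}{\sqrt{4\pi KL}} .
\]
The same computation bounds the $\Q_S$-expectation of this function by $Ce^u/(\beta K)$ conditionally on the weights at any one node. By a union bound over nodes and \eqref{eq:deg}, the failure of $\cI\cap\cO$ removes only a fraction $O(a(\theta_*)+b(\theta_*))=o(1)$.

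(b) We have to keep $\cI$ while placing $Z_S$ in a short interval. Let $\lambda_i=\beta+(2i/N-1)\eta/K$ for $0\le i\le N$. Couple the measures $\Q_S^{\lambda_i}$, independently for each pair inside $S$, so that each weight is nondecreasing in $i$. By Harris' inequality and \eqref{eq:deg}, $\cI$ holds at $i=0$, and hence for all $i$, with probability at least $e^{-(1+o(1))a(\theta_*)}$.

The means of $Z_S$ at $i=0$ and $i=N$ are $t\mp(\frac12+o(1))K\eta$. So $Z_S$ starts below $t$ and ends above $t$, except with probability $2e^{-D}$. Each increment of $Z_S$ is a sum of independent variables in $[0,2B]$ with total mean at most $1$. By Chernoff's bound it exceeds $2BD$ with probability at most $2e^{-D}$. Hence, for some deterministic $i$,
\[
\Q_S^{\lambda_i}(\cI,\ \cO,\ t\le Z_S\le t+2BD)\ge\frac1{2N}e^{-(1+o(1))(a(\theta_*)+b(\theta_*))}=e^{-(1+o(1))M}.
\]
The function $\lambda V-N\Lambda(\lambda)$ is maximal at $\beta$, and $\beta BD=o(M)$. So on this event $d\p/d\Q_S^{\lambda_i}\ge\binom nK^{-1}e^{u-o(M)}$, which proves (b).
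\end{proof}

\subsection{A Concentrated Level.}

Let $R=n^{10}$ and $\varphi(x)=\log(1+e^{2x})$. This function is convex and increasing. It satisfies
\[
\varphi'\le2\min(1,\varphi),\qquad\varphi''\le2\varphi',\qquad\varphi\le C(1+x_+)\varphi',\qquad 1/\varphi\le1+e^{-2x}.
\]
For a nonempty separated family $\mathcal A$, let $\tau_{\mathcal A}$ solve $\sum_{S\in\mathcal A}\varphi(\beta(Z_S-\tau_{\mathcal A}))=R$. Define
\[
\tau\triangleq\max_{\mathcal A}\tau_{\mathcal A},\qquad x_S\triangleq\beta(Z_S-\tau).
\]
Then $\sum_{S\in\mathcal A}\varphi(x_S)\le R$ for every separated family, with equality for a maximizing one. In particular
\begin{equation}\label{eq:Ytau}
\sum_{S\in\cP}\varphi(x_S)\le R,\qquad Y(t)\le R\big(1+e^{2\beta(\tau-t)}\big).
\end{equation}

\begin{lemma}\label{lem:tau}
On $[-B,B]^{\binom n2}$ the function $\tau$ is convex and nondecreasing, and $x_S\le n^2$ for all $S$. At each point $\tau$ has a subgradient with entries in $[0,1]$ and norm at most $D$. Its restriction to the pairs meeting any four given nodes has norm at most $3\sqrt D$. Moreover,
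\begin{equation}\label{eq:Etau}
\beta\,\E\tau\ge\beta V-(1+o(1))M-O(\log n).
\end{equation}
\end{lemma}
\begin{proof}
Each $\tau_{\mathcal A}$ is convex, because its epigraph is a sublevel set of a convex function. Its gradient is $\sum_{S\in\mathcal A}\rho_S\one\{e\subset S\}$, where the probability vector $\rho$ is proportional to $\varphi'(\beta(Z_S-\tau_{\mathcal A}))$.

Two uniformly random sets share more than $D$ nodes with negligible probability. So there is a separated family of size $2R$. This gives $\tau\ge-BN$ and $x_S\le n^2$. For a maximizing family it follows that $\sum\varphi'(x_S)\ge cR/n^2$, and so $\max_S\rho_S\le1/N$. The squared norm of the gradient is
\[
\sum_{S,T}\rho_S\rho_T\binom{|S\cap T|}2\le1+D^2/2 .
\]
For the restriction the corresponding bound is $4K/N+4D$.

By Proposition \ref{prop:count}, $\E Y(t)\ge2R$ for some $t$ with $\beta(V-t)=(1+o(1))M+O(\log n)$. Then \eqref{eq:Ytau} and (T1) give
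\[
1\le\E e^{2\beta(\tau-t)}\le C\exp\big(2\beta(\E\tau-t)+C(\beta BD)^2\big).
\]
Since $(\beta BD)^2=o(M+1)$, this proves \eqref{eq:Etau}.
\end{proof}

For $W\subset[n]$, let $\cF_W$ be generated by the weights of the pairs disjoint from $W$, and put $\tau_W=\E[\tau\mid\cF_W]$. Let $\cG$ be the event that every high set is regular and
\[
\sum_Se^{\beta(Z_S-V)}\le e^{D/10},\qquad\tau\ge V-\frac D{10\beta},\qquad|\tau-\tau_W|\le\eta\ \text{ for all }|W|\le4 .
\]
The first sum has mean $1$. So $\p(\cG^c)$ is negligible, by Lemmas \ref{lem:reg} and \ref{lem:tau} and (T1). On $\cG$ the following hold.
\begin{itemize}
\item[(G1)] Two high sets share at most $D$ or at least $K-d$ nodes. Since $K-2d>D$, the second alternative is an equivalence relation. We call its classes \emph{clusters}. The high peaks are exactly the best sets of the clusters.
\item[(G2)] Every high set has $Z_S=(1+\en)\beta N$. The sum of $\varphi(x_S)$ over the sets which are not very high is at most $e^{-D/5}$, because for them $\varphi(x_S)\le e^{2x_S}\le e^{D/5-D/2}e^{\beta(Z_S-V)}$.
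\item[(G3)] $\sum_{S\in\cP}\varphi(x_S)\ge R-e^{-D/5}$, because a separated family has at most one member in each cluster.
\end{itemize}

\subsection{Removing a Few Nodes.}

Fix $W$ with $|W|\le4$. Let $\cP_W$ be the family of high peaks of the weighted graph induced on $[n]\setminus W$, with all parameters unchanged. It is $\cF_W$-measurable. For $A\in\cP_W$ and $J\subset W$ put
\[
\xi^W_{A,J}=\max\{Z_T:\ |A\setminus T|\le d,\ T\cap W=J\}.
\]
Let $T_A$ be the set attaining $\max_J\xi^W_{A,J}$, and put $\tilde x_A=\beta(Z_{T_A}-\tau_W)$. Let $\cG_W$ be the event $\{\p(\cG^c\mid\cF_W)\le\p(\cG^c)^{1/2}\}$. Its complement has negligible probability.

\begin{lemma}\label{lem:cav}
\textup{(a)} On $\cG$, the map $A\mapsto T_A$ is an injection from $\cP_W$ to $\cP$, and its image contains every very high peak. Also $\tilde x_A=x_{T_A}+\en$.

\textup{(b)} There are $\cF_W$-measurable numbers $\mu^W_{A,j}$ such that, outside an event of uniformly negligible conditional probability,
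\[
\Big|\xi^W_{A,J}-\mu^W_{A,|J|}-\sum_{v\in J}Z_{v,A}\Big|\le\eta\quad\text{for all }J\subset W .
\]

\textup{(c)} On $\cG_W$ we have $\sum_{A\in\cP_W}\|\varphi(\tilde x_A)\|_4\le\exp(\log^Cn)$, where the norm is conditional on $\cF_W$.
\end{lemma}
\begin{proof}
(a) By (G1), $T_A$ is the best set of the cluster of $A$, and distinct members of $\cP_W$ lie in distinct clusters. Let $S$ be a very high peak, and replace the nodes of $S\cap W$ by nodes outside $S\cup W$. By (R2) and (R3) this costs $o(D/\beta)$. So the cluster of $S$ has a member avoiding $W$, and the best such member belongs to $\cP_W$. The last assertion follows from $\beta\eta=\en$.

(b) As a function of the weights meeting $W$, the difference $\xi^W_{A,J}-\sum_{v\in J}Z_{v,A}$ is a maximum of affine functions. Each has at most $8d$ nonzero coefficients, all equal to $\pm1$. Apply (T1). By symmetry the conditional mean depends on $J$ only through $|J|$.

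(c) Let $y_A$ be a conditional median of $\tilde x_A$. The value $Z_{T_A}$ is convex and $2\sqrt K$-Lipschitz in the weights meeting $W$, and $\varphi(x+y)\le e^{2|y|}\varphi(x)$. So (T1) gives $\|\varphi(\tilde x_A)\|_4\le Ce^{CB^2L}\varphi(y_A)$. On $\cG_W$, part (a) and \eqref{eq:Ytau} give
\[
\frac13\sum_A\varphi(y_A)\le\E\Big[\one_\cG\sum_A\varphi(\tilde x_A)\,\Big|\,\cF_W\Big]\le2R .\qedhere
\]
\end{proof}

We use part (c) through H\"older's inequality. Consider, on $\cG_W$, a sum over $A$ of terms bounded by $n^C\varphi(\tilde x_A)$, or a sum over pairs $A,A'$ of products of two such terms. In each term we may discard an event of uniformly negligible conditional probability. The expected total change is negligible.

\section{Gumbel Fluctuations. Proof of Theorem \ref{thm:value}.}

Put $\ell=\log(R/\pi)$. The main work of this section is the following.

\begin{proposition}\label{prop:gumbel}
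For every $\alpha\in(0,1)$ we have $X_n\triangleq\beta(\Psi-\tau)-\ell\Rightarrow\mathrm{Gumbel}$. Moreover, $\E|\{S\in\cP:x_S\ge\ell+x\}|\to e^{-x}$ for every real $x$.
\end{proposition}

We measure errors with the following weight. Let $\kappa=1/\log n$ and
\[
G(x)=e^{2x}(1+e^x)^{-1-\kappa}(1+e^x/R^2)^{-1+\kappa},\qquad\Sigma=\E\sum_{S\in\cP}G(x_S).
\]
Logarithmic differentiation gives
\begin{equation}\label{eq:G}
0\le G'\le2G,\qquad|G''|\le CG,\qquad G-G'\ge\kappa G-\frac{2G}{1+e^x}\ge\kappa G-2\varphi .
\end{equation}
The function $G$ is within constant factors of $\min(e^{2x},e^x,R^2)$. So $c\varphi\le G\le CR^2\varphi$ on $(-\infty,n^2]$, and $cR\le\Sigma\le CR^3$.

\subsection{Loose Nodes.}

Call a node $v$ of a peak $S$ \emph{loose} if some $T\not\ni v$ has $|S\cap T|>D$ and $Z_T\ge Z_S-2B$. Let $k_S$ be the number of loose nodes of $S$.

\begin{lemma}\label{lem:loose}
$\E\sum_{S\in\cP}G(x_S)k_S\le\en\sqrt K\,\Sigma$.
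\end{lemma}
\begin{proof}
Fix $v$ and take $W=\{v\}$. For $A\in\cP_W$ write $f_A=\xi^W_{A,\{v\}}$. Up to a negligible error we may work on $\cG\cap\cG_W$ and consider only peaks of the form $T_A$. If $v$ is loose in $T_A$, then a member of its cluster avoids $v$ and is within $2B$ of it. Hence
\begin{equation}\label{eq:window}
Z_A<f_A\le Z_A+2B ,
\end{equation}
and $G(x_{T_A})\le2G(x_A)$. Call $A$ \emph{firm} if $\mu^W_{A,1}\le Z_A-\theta_1+3\eta$. This property is $\cF_W$-measurable.

\emph{Step 1: the sets which are not firm contribute a negligible amount.} If $u\notin A\cup\{v\}$, then $A\in\cP_{\{u,v\}}$. Apply Lemma \ref{lem:cav}(b,c) to $\{u,v\}$, for each $u$. Apart from sets $A$ whose expected total weight $G(x_A)$ is negligible, we obtain
\[
\mu^{\{u,v\}}_{A,1}+Z_{u,A}-\eta\le\xi^{\{u,v\}}_{A,\{u\}}<Z_A\quad\text{for all }u\notin A\cup\{v\}.
\]
The second inequality holds because $A\in\cP_W$. By (R4), there are then $2d$ nodes $u$ with $\mu^{\{u,v\}}_{A,1}\le Z_A-\theta_1+\eta$.

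Keep $\cF_W$ fixed and resample the weights at $v$. The set attaining $f_A$ contains at most $d$ of these $2d$ nodes. So one of them, say $u$, is missed with probability at least $1/2$, and then $f_A=\xi^{\{u,v\}}_{A,\{v\}}$. The right side does not involve the weights at $u$. Applying Lemma \ref{lem:cav}(b) to both sides gives $\mu^W_{A,1}\le\mu^{\{u,v\}}_{A,1}+2\eta$. Thus $A$ is firm.

\emph{Step 2: for firm $A$, the event \eqref{eq:window} is unlikely.} All probabilities in this step are conditional on $\cF_W$. By Lemma \ref{lem:cav}(b), outside a negligible event $f_A>Z_A$ implies $Z_{v,A}>\theta_1-4\eta$. So \eqref{eq:deg} gives
\begin{equation}\label{eq:enter}
\p(f_A>Z_A)\le11d/n .
\end{equation}
Let $\chi(y)=\min((y-Z_A)_+,4B)$. For $u\in A$, let $f_A^u$ be the value of $f_A$ after $Z_{uv}$ is replaced by an independent copy $Z'_{uv}$. By exchangeability,
\[
\E[Z_{v,A}\chi(f_A)]=\sum_{u\in A}\E\big[(Z'_{uv}-Z_{uv})_+\big(\chi(f_A^u)-\chi(f_A)\big)\big].
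\]
Each integrand on the right is nonnegative. If \eqref{eq:window} holds and $u$ lies in the set attaining $f_A$, it equals $(Z'_{uv}-Z_{uv})_+^2$. This excludes at most $d$ nodes $u\in A$. The squares are independent, have mean $1$, and are at most $4B^2$. So, outside a negligible event, any $K-d$ of them sum to at least $K/2$. The left side is at most $CB^3\sqrt K\,d/n$, by \eqref{eq:enter} and Hoeffding's inequality for $Z_{v,A}$. Therefore \eqref{eq:window} has probability at most $CB^3d/(n\sqrt K)$.

\emph{Step 3: summation.} On $\cG_W$, \eqref{eq:enter} shows that for firm $A$ the event $\cG\cap\{T_A=A\}$ has conditional probability at least $1/2$. Hence
\[
\E\Big[\one_{\cG_W}\sum_{A\text{ firm}}G\big(\beta(Z_A-\tau_W)\big)\Big]\le C\Sigma .
\]
By Step 2 the node $v$ contributes at most $CB^3d\,\Sigma/(n\sqrt K)$. Summing over $v$ proves the lemma.
\end{proof}

\subsection{Integration by Parts.}

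Let $\Psi_S=\max\{Z_T:|S\cap T|\le D\}$ and $y_S=\beta(\Psi_S-\tau)$.

\begin{lemma}\label{lem:stein}
Suppose that $|g|+|g'|+|g''|\le CG$ on $(-\infty,n^2]$, and that $\psi$ is bounded by $C$ and $C$-Lipschitz. Then
\[
\Big|\E\sum_{S\in\cP}(g-g')(x_S)\,\psi(y_S)\Big|\le\en\Sigma .
\]
\end{lemma}
\begin{proof}
Fix $S$ and write $I=\one\{S\in\cP\}$, $H=g(x_S)\psi(y_S)$ and $H_1=g'(x_S)\psi(y_S)$. For $e\subset S$, a superscript $e$ means that $Z_e$ has been set to $-B$. Put $\Delta_e=(\tau-\tau^e)+(\Psi_S-\Psi_S^e)$. Both terms lie in $[0,2B]$. By Lemma \ref{lem:tau} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Delta}
\sum_{e\subset S}\Delta_e\le2B\big(\sqrt N\,D+D^2\big)=\en N .
\end{equation}
Taylor's formula gives $H_1^e=H_1+O(\beta BG(x_S))$ and
\[
H=H^e+\beta(Z_e+B)H_1^e+O\big(\beta(\beta B^2+\Delta_e)G(x_S)\big).
\]
The variables $I^e,H^e,H_1^e$ are independent of $Z_e$. Also $I^e\le I$, $\E Z_e=0$ and $\E[Z_e(Z_e+B)]=1$. Therefore
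\[
\E[Z_eIH]=\beta\,\E[IH_1]+O\Big(\beta B\,\E\big[I(\beta B^2+\Delta_e)G(x_S)\big]+B\,\E\big[(I-I^e)G(x_S)\big]\Big).
\]
If $I=1$ and $I^e=0$, then lowering $Z_e$ lets a set $T$ with $|S\cap T|>D$ and $e\not\subset T$ catch up with $S$. So an endpoint of $e$ is loose. Hence $\sum_{e\subset S}(I-I^e)\le IKk_S$.

Sum over $e\subset S$ and over $S$. By \eqref{eq:Delta}, Lemma \ref{lem:loose} and $K^{3/2}\le\beta N$,
\[
\E\sum_{S\in\cP}Z_SH=\beta N\,\E\sum_{S\in\cP}H_1+\en\beta N\Sigma .
\]
By (G2) we may replace $Z_S$ on the left by $\beta N$, with an error of the same form.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gumbel}]
First take $g=G$ and $\psi=1$. By \eqref{eq:G} and \eqref{eq:Ytau} we get $\kappa\Sigma-2R\le\en\Sigma$, so
\begin{equation}\label{eq:Sigma}
\Sigma\le3R\log n .
\end{equation}
Next fix a $C^1$ function $f$ which vanishes on a left half-line and has $f,f'$ bounded. Put
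\[
c_f=\int f(x)e^{-x}dx,\qquad q(x)=Rf(x-\ell)-c_f\varphi(x).
\]
Since $\int\varphi(x)e^{-x}dx=\pi$, we have $\int q(x)e^{-x}dx=0$. So
\[
g(x)=e^x\int_x^\infty q(u)e^{-u}du=-e^x\int_{-\infty}^xq(u)e^{-u}du
\]
solves $g-g'=q$. The second formula gives $|g|\le Ce^{2x}$ for $x\le0$. The first gives $|g|\le C\min(e^x,R)+C(1+x)$ for $x\ge0$. Also $|q|+|q'|\le CG$ on $(-\infty,n^2]$. Thus Lemma \ref{lem:stein} applies. With \eqref{eq:Sigma} it shows, for fixed bounded Lipschitz $\psi$, that
\[
\E\sum_{S\in\cP}f(x_S-\ell)\psi(y_S-\ell)=\frac{c_f}R\,\E\sum_{S\in\cP}\varphi(x_S)\psi(y_S-\ell)+o(1).
\]
Every peak other than the optimal set has $y_S-\ell=X_n$. The optimal set has $\varphi(x_S)\le3n^2=o(R)$. By (G3),
\begin{equation}\label{eq:mecke}
\E\sum_{S\in\cP}f(x_S-\ell)\psi(y_S-\ell)=c_f\,\E\psi(X_n)+o(1).
\end{equation}
Taking $\psi=1$ and approximating a step function from both sides proves the second assertion. In particular $\limsup\p(X_n\ge x)\le e^{-x}$.

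Pass to a subsequence along which the law of $X_n$ converges to a law $\nu$ on $[-\infty,\infty]$. Let $F(x)=\nu([-\infty,x])$. By \eqref{eq:mecke}, the mean measure of the points $(x_S-\ell,y_S-\ell)$, $S\in\cP$, converges vaguely on $\mathbb R\times[-\infty,\infty]$ to $e^{-x}dx\,\nu(dy)$. The limit gives no mass to the diagonal. The optimal set is the unique peak with $y_S<x_S$. Hence $dF(x)=e^{-x}F(x)\,dx$ on $\mathbb R$. Since $F(x)\to1$ as $x\to\infty$, we conclude that $F(x)=\exp(-e^{-x})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:value}.}

Define $m_n\triangleq\E\tau+\ell/\beta$, so that
\begin{equation}\label{eq:decomp}
\Psi=m_n+X_n/\beta+(\tau-\E\tau).
\end{equation}

Let $\alpha>1/9$. By (T1) the last term is of order at most $BD=o(M/\beta)$. So \eqref{eq:Etau} and Proposition \ref{prop:gumbel} give $\Psi\ge V-(1+o(1))M/\beta$ w.h.p. Together with Proposition \ref{prop:upper} this proves (b).

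Let $\alpha\le1/9$. Then $\beta BD=\en$, so $\beta(\tau-\E\tau)=\en$ outside a negligible event. Hence $\beta(\Psi-m_n)\Rightarrow\mathrm{Gumbel}$. By \eqref{eq:Ytau} and (T1), $\E Y(m_n)^2=O(R^2)$, so that event contributes $o(1)$ to $\E Y(m_n)$. The second assertion of Proposition \ref{prop:gumbel} now gives $\E Y(m_n)\to1$. Since $Y$ is monotone, Proposition \ref{prop:count}(a) forces $\beta(V-m_n)=\frac12\log(4\pi KL)+o(1)$. This proves (a). \qed

\section{Gaussian Fluctuations. Proof of Theorem \ref{thm:law}.}

It remains to identify the fluctuations of $\tau$. Put
\[
U=\sum_{S\in\cP}\varphi'(x_S),\qquad U_e=\sum_{S\in\cP}\varphi'(x_S)\one\{e\subset S\},\qquad\bar p=N\Big/\binom n2 .
\]
Then $U\le2R$ and $\sum_eU_e=NU$. The next lemma implies that the peaks cover all pairs almost evenly.

\begin{lemma}\label{lem:switch}
If $e,e'$ are disjoint pairs, then $\E U_e^2\le(1+\en)\E[U_eU_{e'}]+CR$.
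\end{lemma}
\begin{proof}
The diagonal terms of $U_e^2$ sum to at most $4R$. Take $W=e\cup e'$ and put $w_A=\varphi'(\tilde x_A)$. Throughout the proof we condition on $\cF_W$ and work on $\cG_W$. By Lemma \ref{lem:cav}(a,c) and (G2), it suffices to show for distinct $A,A'\in\cP_W$ that
\begin{equation}\label{eq:switch}
\E[w_Aw_{A'};\,e\subset T_A,\ e\subset T_{A'}]\le(1+\en)\,\E[w_Aw_{A'};\,e\subset T_A,\ e'\subset T_{A'}],
\end{equation}
up to a negligible multiple of $\|w_A\|_4\|w_{A'}\|_4$.

For $v\in W$, consider the total weights from $v$ to $A\setminus A'$ and from $v$ to $A'\setminus A$. These eight sums are independent, and each has between $K-D$ and $K$ terms. Map them by the quantile transform to independent $\mathcal N(0,K)$ variables $h_v,h'_v$. Apply (T2) to these sums, and Hoeffding's inequality to the weights from $v$ to $A\cap A'$. Outside a negligible event we get
\[
|h_v|,|h'_v|\le\sqrt K\,n^{\delta/10},\qquad|Z_{v,A}-h_v|\le\eta,\qquad|Z_{v,A'}-h'_v|\le\eta .
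\]
Define $g_J(h)=\mu^W_{A,|J|}+\sum_{v\in J}h_v$ and
\[
\omega(h)=\varphi'\Big(\beta\big(\max_Jg_J(h)-\tau_W\big)\Big),\qquad\Gamma(h)=\max_{J\supset e}g_J(h)-\max_{J\not\supset e}g_J(h).
\]
By Lemma \ref{lem:cav}(b), outside a negligible event $|\xi^W_{A,J}-g_J(h)|\le5\eta$ for all $J$. In that case $w_A=(1+\en)\omega(h)$ and
\[
\Gamma(h)>10\eta\ \Longrightarrow\ e\subset T_A\ \Longrightarrow\ \Gamma(h)>-10\eta .
\]
The ratio $\omega(h)/\omega(0)$ lies between $\exp(\pm2\beta\sum_v|h_v|)$. It follows that $\|\omega(h)\|_4\le n^C\omega(0)\le n^{C+2}\|w_A\|_4$. So negligible events may also be discarded from expectations involving $\omega$.

Let $r_A^\pm=\E[\omega(h);\,\Gamma(h)>\mp10\eta]$, and define $r_{A'}^\pm$ in the same way. By symmetry these numbers do not change when $e$ is replaced by $e'$. Since $h$ and $h'$ are independent, up to the permitted errors the left expectation in \eqref{eq:switch} is at most $(1+\en)r_A^+r_{A'}^+$, and the right one is at least $(1-\en)r_A^-r_{A'}^-$.

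Finally, add $20\eta$ to $h_v$ for both $v\in e$. This raises $\Gamma$ by at least $20\eta$ and does not decrease $\omega$. On the region $\max_v|h_v|\le\sqrt Kn^{\delta/10}$ it changes the Gaussian density by a factor $1+\en$. Hence $r_A^+\le(1+\en)r_A^-$, up to a negligible multiple of $\|w_A\|_4$. The same holds for $A'$, and \eqref{eq:switch} follows.
\end{proof}

\begin{proposition}\label{prop:var}
$\operatorname{Var}\big(\tau-\bar p\sum_eZ_e\big)\le\en K^4/n^2+o(1)$.
\end{proposition}
\begin{proof}
By symmetry and $\sum_eU_e=NU$, we have $\binom n2\binom{n-2}2\E[U_eU_{e'}]\le N^2\E U^2$ for disjoint $e,e'$. With Lemma \ref{lem:switch} this gives
\begin{equation}\label{eq:even}
\E\sum_e(U_e-\bar pU)^2=\binom n2\big(\E U_e^2-\bar p^{\,2}\E U^2\big)\le n^2\big(\en p^4R^2+CR\big).
\end{equation}
Let $\cG'$ be the event that $\cG$ holds and every peak has $x_S\le2\log R$. By \eqref{eq:Sigma} it fails with probability $O(R^{-1}\log n)$. On $\cG'$, (G3) gives $U\ge cR/\log n$.

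Let $\tau'$ be the level after $Z_e$ is replaced by an independent copy $Z'_e$. The original family $\cP$ is separated, so its $\varphi$-sum for the new weights and level is at most $R$. On $\cG'$, convexity of $\varphi$ and (G3) give
\[
R\ge R-e^{-D/5}+\beta\big(U_e(Z'_e-Z_e)+U(\tau-\tau')\big).
\]
Write $F=\tau-\bar p\sum_eZ_e$, and let $F'$ be its value after the replacement. Then on $\cG'$
\[
F-F'\le2B\,|U_e/U-\bar p|+e^{-D/5},
\]
and always $|F-F'|\le4B$. The Efron--Stein inequality $\operatorname{Var}F\le\sum_e\E(F-F')_+^2$ and \eqref{eq:even} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
By \eqref{eq:decomp} and Proposition \ref{prop:var}, w.h.p.
\[
\Psi=m_n+X_n/\beta+\bar p\sum_eZ_e+o(1+K^2/n).
\]
Here $X_n\Rightarrow\mathrm{Gumbel}$. The sum $\bar p\sum_eZ_e$ is asymptotically normal, with standard deviation $(1+o(1))K^2/(\sqrt2\,n)$. The quantity $\beta K^2/n\sim2\sqrt L\,K^{3/2}/n$ tends to $0$ if $\alpha<2/3$, and to infinity if $\alpha\ge2/3$. The theorem follows.
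\end{proof}

\section{Overlap Gap Property.}\label{sec:ogp}

In this section $Z_S$ and $Z_{v,S}$ count edges of $\G(n,1/2)$ before the clique is planted.

\subsection{Preliminary Estimates.}

\begin{lemma}\label{lem:up}
For every $\alpha\in(0,1)$, w.h.p.\ $\Psi_K(z+1)\ge\Psi_K(z)+z/2-4\sqrt{K\log n}$ for all $0\le z<K$.
\end{lemma}
\begin{proof}
Fix $S$ with $|S\cap\PC|=z$, and let $j=K-z$. In the planted graph, average the gain over all exchanges of a node of $S\setminus\PC$ for a node of $\PC\setminus S$. This average has mean $z+(j-1)/2-(K-1)/2=z/2$. It is an affine function of at most $2jK$ independent Bernoulli variables, with coefficients at most $2/j$ in absolute value. By Hoeffding's inequality it is below $z/2-4\sqrt{K\log n}$ with probability at most $n^{-4j}$. There are at most $n^{2j}$ choices of $S$.
\end{proof}

Let $\lambda=\lfloor c_0\sqrt{K\log n}\rfloor$ with $c_0\in(0,1)$. For $J\subset\PC$, give each set the \emph{score} $Z_S+\lambda|S\cap J|+\zeta_S$. Here the $\zeta_S$ are independent uniform variables on $[0,1]$, which break ties. Let $\Psi^J$ be the largest score. We show that a bonus on one node has little effect.

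\begin{lemma}\label{lem:bonus}
For $v\in\PC\setminus J$ we have $\E[\Psi^{J\cup\{v\}}-\Psi^J]\le\lambda p\,n^{Cc_0}$, where $C$ does not depend on $c_0$.
\end{lemma}
\begin{proof}
Use the scores for $J$. Let $S^*$ be the best set, $S_v$ the best set containing $v$, and $A$ the best set avoiding $v$. The increment lies in $[0,\lambda]$. It vanishes outside the event $\cE$ that the score of $S_v$ exceeds $\Psi^J-\lambda$. The nodes outside $J$ are exchangeable, so $\p(v\in S^*)\le2p$. We compare $\p(\cE)$ with this probability by adding $m=10\lambda$ edges in two different ways.

Suppose that a graph $H$ has $j$ edges in a set $F$ of $f$ pairs, with $|j-f/2|\le s$. Let $H'$ be obtained by adding $m$ edges of $F$. A uniformly random addition leads from $H$ to $H'$ with probability $\binom{f-j}m^{-1}$. A uniformly random deletion leads back with probability $\binom{j+m}m^{-1}$. For $(f,s)=(N,K^{3/2}\sqrt{\log n})$ and for $(f,s)=(K,\sqrt{K\log n})$, the ratio of these probabilities satisfies
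\begin{equation}\label{eq:ratio}
\binom{j+m}m\Big/\binom{f-j}m\le e^{Cm(s+m)/f}\le n^{Cc_0}.
\end{equation}

\emph{Adding edges inside $S_v$.} Let $\cE'=\cE\cap\{|S^*\cap S_v|>2K/3\}$. Outside a negligible event, every $K$-set spans $N/2\pm K^{3/2}\sqrt{\log n}$ edges. Take such a graph $H\in\cE$, and add $m$ random edges inside $S_v$. The new graph $H'$ has the same set $S_v$ and lies in $\cE$. In particular, $F$ is determined by $H'$.

Suppose that $H'\notin\cE'$. Then $S^*(H')$ contains at most a fraction $8/9+o(1)$ of the edges of $S_v$. Outside a negligible event, a random deletion removes at most $0.9m$ edges from $S^*(H')$. It then leaves $S_v$ behind by at least $\lambda$, so it cannot lead back to one of our graphs $H\in\cE$. Summing \eqref{eq:ratio} over all pairs $(H,H')$ gives $\p(\cE)\le n^{Cc_0}\p(\cE')$, up to a negligible term.

\emph{Adding edges from $v$ to $A$.} The set $A$ does not depend on the edges at $v$. So $|Z_{v,A}-K/2|\le\sqrt{K\log n}$, except with probability $2n^{-2}$. Take such a graph $H\in\cE'$ with $v\notin S^*$, so that $S^*=A$. At least a fraction $1/3-o(1)$ of the missing edges from $v$ to $A$ end in $S_v$. Add $m$ random missing edges from $v$ to $A$. With probability at least $1/2$, at least $\lambda$ of them end in $S_v$. Then $S_v$ overtakes $A$, and $v\in S^*(H')$. By \eqref{eq:ratio},
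\[
\p(\cE',\ v\notin S^*)\le2n^{Cc_0}\,\p(v\in S^*)+2n^{-2}.
\]
The two comparisons give $\p(\cE)\le pn^{Cc_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ogp}.}

If $\alpha>2/3$, then $\lfloor K^2/n\rfloor>8\sqrt{K\log n}$, and Lemma \ref{lem:up} gives (b).

Let $\alpha<2/3$, so that $p\sqrt{K\log n}=\en$. Choose $c_0$ so small that $\lambda pn^{Cc_0}=o(1)$. Applying Lemma \ref{lem:bonus} $K$ times gives $\E[\Psi^{\PC}-\Psi^\emptyset]=o(K)$.

We next compare $\Psi^\emptyset$ with $\Psi_K(0)$, which is the optimum in a random graph on $n-K$ nodes. Let $n-K<n'\le n$, and delete a uniformly random node of $\G(n',1/2)$. With probability at most $2p$ it lies in a chosen optimal set $S$. In that case replace it by a uniformly random node of a set $T$ disjoint from $S$. The average loss is
\[
\frac{2Z_S}K-\frac{K-1}{K^2}\big(Z_{S\cup T}-Z_S-Z_T\big).
\]
Outside a negligible event, all sets of size $K$ or $2K$ have edge counts within $O(K^{3/2}\sqrt{\log n})$ of their means, and then this loss is $O(\sqrt{K\log n})$. Summing over $n'$ gives
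\[
\E[\Psi^\emptyset-\Psi_K(0)]\le1+O\big(Kp\sqrt{K\log n}\big)=o(K).
\]

Thus $\Psi^{\PC}-\Psi_K(0)$ is nonnegative with mean $o(K)$, so it is at most $K$ w.h.p. Planting adds at most $z^2/2$ edges to a set with overlap $z$. Hence w.h.p., for all $z$,
\[
\Psi_K(z)\le\Psi^{\PC}-\lambda z+z^2/2\le\Psi_K(0)+K-\lambda z+z^2/2 .
\]
For $\lambda/2\le z\le\lambda$ the right side is at most $\Psi_K(0)+K-3\lambda^2/8$. On the other hand, Lemma \ref{lem:up} gives $\Psi_K(z_0)\ge\Psi_K(0)-o(K)$ and $\Psi_K(\lfloor K/2\rfloor)\ge\Psi_K(0)$. Since $K=o(\lambda^2)$, this proves (a). \qed

\end{document}
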